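\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\St}{\mathbb S}
\newcommand{\al}{\alpha}
\newcommand{\aln}{\alpha^{(n)}}
\newcommand{\ox}{\otimes}
\newcommand{\sm}{\wedge}
\newcommand{\wH}{\widehat H}

\title{Greek letter elements and finitely generated stable homotopy modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kato and Shimomura detected products of Greek letter elements in the cohomology
of the third Morava stabilizer algebra. We use the Morava stabilizer groups of all
heights to study Greek letter elements at a fixed prime. For every prime $p$ and
every $n$, we show that infinitely many of the elements $\aln_t$ survive to
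nontrivial elements of the stable homotopy groups of spheres. From these we deduce
a statement predicted by Freyd: if the homotopy of a finite spectrum is finitely
generated over the stable homotopy ring, then the spectrum is a wedge of spheres.
We also prove the generating hypothesis for maps that are nonzero in mod $p$
homology and whose target has torsion-free homology.
\end{abstract}

\maketitle

\section{Introduction}

The $n$-th Greek letter elements $\aln_t$ are defined in the Adams-Novikov
$E_2$-term of the sphere spectrum $S$ for all $n$, $t$ and $p$ \cite{mrw}. Their
survival is usually proved by means of Smith-Toda spectra. This gives $\al_t$ for
$p\ge3$, $\beta_t$ for $p\ge5$ and $\gamma_t$ for $p\ge7$ (see \cite{green}).
Smith-Toda spectra $V(n)$ have recently been constructed at a prime depending on
$n$ \cite{openai}, and the elements have been studied in the $E(n)$-local sphere
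in \cite{sy} and \cite{kss}. At a fixed prime, however, $V(n)$ does not exist for
large $n$ \cite{nave}.

Our first result needs no Smith-Toda spectrum. For integers, ``almost all'' means
``all outside a set of density zero''.

\begin{theorem}\label{greek}
For every prime $p$ and every $n\ge1$, there is an integer $k\ge1$ with the
following properties.
\begin{enumerate}
\item For all sufficiently large $t$ with $(p-1)t\equiv1\bmod p^k$, the element
$\aln_t$ is a permanent cycle. It represents an element $x_t\in\pi_*(S)$ with
$px_t=0$.
\item If a spectrum $X$ has no cells below dimension $-n$ and $f\colon X\to S$ is
nonzero in mod $p$ homology, then every $x_t$ factors through $f$.
\item For almost all of these $t$, the element $x_t$ is nonzero.
\end{enumerate}
\end{theorem}

Freyd's generating hypothesis \cite{freyd} asserts that a map of finite spectra is
null if it is zero on homotopy groups. Freyd deduced from it that $\pi_*(X)$ is
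finitely generated over $\pi_*(S)$ only in the obvious cases. Another well-known
consequence is that the ring $\pi_*(S)$ is totally incoherent (see \cite{hovey}
and \cite{ss}). To our knowledge, both statements have been known only under the
hypothesis. We prove them without it.

\begin{theorem}\label{main}
Let $X$ be a finite spectrum, integral or localized at any prime. Then $\pi_*(X)$
is a finitely generated $\pi_*(S)$-module if and only if $X$ is a wedge of spheres.
\end{theorem}

\begin{corollary}\label{incoh}
For every prime $p$, no nonzero proper homogeneous ideal of $\pi_*(S)_{(p)}$ is
finitely presented.
\end{corollary}

As for the hypothesis itself, Devinatz \cite{dev} showed at an odd prime that a map
$X\to S$ from a finite spectrum which is zero on homotopy groups becomes null in
$L_1S$. This gives no information if $X$ has type at least two. The next theorem
allows sources of any type.

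\begin{theorem}\label{gh}
Let $f\colon X\to Y$ be a map of finite $p$-local spectra, where
$H_*(Y;\Z_{(p)})$ is torsion-free. If $f$ is nonzero in mod $p$ homology, then it
is nonzero on homotopy groups in infinitely many dimensions.
\end{theorem}

The method of detection comes from Kato and Shimomura \cite{ks}. They send an
element to the cohomology $H^*S(3)$ of the third Morava stabilizer algebra, and then
note that its filtration is too low for a differential to hit it. In our case $n$
is arbitrarily large compared with $p$, so sparseness is not available. We replace
it in section two by the vanishing of the cohomology of the stabilizer group below
dimension $n$ in almost all $p$-adic degrees. The elements $x_t$ are constructed in
section four from the Eilenberg-MacLane space $K(\Z/p,n)$, using the work of Ravenel
and Wilson \cite{rw} and of Carmeli, Schlank and Yanovski \cite{csy}.

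Throughout, $p$ is any prime, and spectra are $p$-local unless stated otherwise.

\section{The stabilizer group in generic degrees}

Our notation for $BP$ is that of \cite{green}. For a $BP_*(BP)$-comodule $N$, put
\[
H^{s,t}N={\rm Ext}^{s,t}_{BP_*(BP)}(BP_*,N),
\]
and let $I_h=(p,v_1,\dots,v_{h-1})$, with $I_0=0$. Fix $n\ge1$. Let $E$ be the
Morava $E$-theory of the Honda formal group of height $n$ over $\F_{p^n}$, let
$\G$ be its extended stabilizer group, and put $E_*(N)=E_*\ox_{BP_*}N$. The
endomorphism ring $\mathcal O$ of the formal group has a uniformizer $\Pi$ with
$\Pi^n=p$. We put $\St_i=1+\Pi^i\mathcal O$, so that
$H^*(\St_1,\F_{p^n})=\F_{p^n}\ox H^*S(n)$.

\begin{theorem}[Morava, see \cite{devm}]\label{morava}
If $N$ is a finitely presented comodule killed by a power of $I_n$, then
$H^{s,t}(v_n^{-1}N)=H^s(\G,E_t(N))$. This group is finite, and restricts
injectively to $H^s(\St_1,E_t(N))$.
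\end{theorem}

We interpolate the internal degree as in \cite[\S14]{hst}. Give
$\Omega=\varprojlim_k\Z/(p^k|v_n|)$ its Haar measure of total mass one. If $J$ is
an invariant ideal with radical $I_n$, then $v_n^{p^k}$ is invariant modulo $J$
for large $k$. Identifying degrees by this element, we obtain $E_\tau(N/J)$ and
$H^{s,\tau}(v_n^{-1}N/J)$ for $\tau\in\Omega$, and these are locally constant in
$\tau$. For a finitely presented comodule $N$, put
\[
E_\tau(N)=\varprojlim_JE_\tau(N/J),\qquad
\wH^{s,\tau}N=H^s(\G,E_\tau(N))=\varprojlim_JH^{s,\tau}(v_n^{-1}N/J).
\]
As a functor to $E_0$-modules, $E_\tau(-)$ is isomorphic to $E_0(-)$ or $E_1(-)$.
It is therefore exact, and $\wH$ has long exact sequences.

\begin{theorem}\label{vanish}
There is a subset of $\Omega$ of measure one, invariant under translation by
integers, on which
\[
\wH^{s,\tau}(BP_*/I_h)=0\qquad\text{for $0\le h\le n$ and $s<n-h$.}
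\]
\end{theorem}

We call the elements of this subset \emph{generic}. The proof counts ranks, and
needs two lemmas.

\begin{lemma}\label{rank}
For each $s$, there is a constant $C$ such that
$\sum_{t\le T}\dim H^{s,t}(BP_*/p)=O(T(\log T)^C)$.
\end{lemma}

\begin{proof}
Let $G$ be the group scheme with coordinate ring $P_*=\F_p[t_1,t_2,\dots]$ and
$\Delta(t_i)=\sum_jt_j\ox t_{i-j}^{p^j}$. It acts on $Q=\F_p[q_0,q_1,\dots]$ by
$q_i\mapsto\sum_jq_j\ox t_{i-j}^{p^j}$, where $|q_i|=|t_i|=2p^i-2$. Put
$\overline Q=Q/(q_0)$. Filtering by the powers of $(v_1,v_2,\dots)$ gives a
spectral sequence from $H^s(G,\overline Q)$ to $H^s(BP_*/p)$ which preserves the
degree \cite[\S4.4]{green}.

Let $b_s(T)$ be the dimension of $H^s(G,\overline Q)$ in degrees at most $T$. For
$s\ge1$, let $a_s(T)$ be that of $H^s(G,Q)$. The assignment $q_i/q_0\mapsto t_i$
identifies $q_0^{-1}Q$ with $\F_p[q_0^{\pm1}]\ox P_*$. Hence
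$H^0(G,Q)=\F_p[q_0]$, and for $s\ge1$ each degree of $H^s(G,Q)$ is a finitely
generated torsion $\F_p[q_0]$-module. Thus $a_s(T)$ is finite, and it is zero for
$T<1$.

The Frobenius kernel $G_1$ has coordinate ring $P_*/(t_1^p,t_2^p,\dots)$ with all
$t_i$ primitive, and $G/G_1\cong G$. It acts on $Q$ by $q_i\mapsto q_i+q_0t_i$,
and so trivially on $\overline Q$. As a $G/G_1$-module, $\overline Q$ is isomorphic
to the $G$-module $Q$ by $q_{i+1}\mapsto q_i$, and this isomorphism does not raise
degrees. The dimension of $H^j(G_1,\F_p)$ in degrees at most $T$ is
$O((\log T)^j)$, and its composition factors are trivial. So the Hochschild-Serre
spectral sequence gives
\begin{equation}\label{b}
b_s(T)=O\bigl((\log T)^s(T+a_1(T)+\dots+a_s(T))\bigr).
\end{equation}

Next, $H^0(G_1,Q)=\F_p[q_0,q_1^p,q_2^p,\dots]$ is the sum of $p$ copies of $Q$
with degrees multiplied by $p$. The groups $H^*(G_1,Q)$ are computed by the tensor
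product over $\F_p[q_0]$ of the complexes with terms $\F_p[q_0,q_i]$ and with
differentials alternately $q_0\partial/\partial q_i$ and
$(q_0\partial/\partial q_i)^{p-1}$. In each factor, $q_0^{p-1}$ kills the
cohomology in positive dimensions. By the K\"unneth theorem it kills $H^j(G_1,Q)$
for $j>0$. Hence $q_0^{s(p-1)}$ kills the cokernel of the edge map
$H^s(G/G_1,H^0(G_1,Q))\to H^s(G,Q)$. In each degree, the cokernel of $q_0$ on
$H^s(G,Q)$ has the same dimension as its kernel, which is a quotient of
$H^{s-1}(G,\overline Q)$. It follows that
\begin{equation}\label{a}
a_s(T)\le p\,a_s(T/p)+s(p-1)b_{s-1}(T).
\end{equation}
If $b_{s-1}(T)=O(T(\log T)^C)$, then iterating \eqref{a} gives
$a_s(T)=O(T(\log T)^{C+1})$. The lemma follows from \eqref{b} by induction on $s$.
\end{proof}

Let $B\ge p$ be a power of $p$. By an ideal \emph{of size $B$}, we mean an ideal
$J=(p,v_1^{a_1},\dots,v_{n-1}^{a_{n-1}})$ with $1\le a_i\le B$, in which each
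generator is invariant modulo the preceding ones. Then $v_n^B$ is invariant
modulo $J$.

\begin{lemma}\label{birth}
For each $s$, there is a constant $C$ such that
$H^{s,t}(BP_*/J)\to H^{s,t}(v_n^{-1}BP_*/J)$ is onto whenever $J$ has size $B$
and $t\ge B^C$.
\end{lemma}

\begin{proof}
The constants in this proof depend only on $p$, $n$ and $s$. Say that a comodule
has \emph{width $D$} if it is $BP_*$-free on finitely many generators with degrees
in $[0,D]$. Let $\Gamma_D\subset BP_*(BP)$ be the subcomodule spanned by the
monomials in the $t_i$ of degree at most $D$. Let $N$ have width $D\ge B$.

We claim that for $D'$ bounded by a fixed power of $D$, the unit
$BP_*\to\Gamma_{D'}$ induces the zero map on $H^j(v_n^{-1}N/J)$ for $j>0$. Each
$g\in\St_1$ satisfies $(g-1)^{(D+1)B^n}=0$ on $E_*(N/J)$. Take the least $m$ with
$p^m\ge(D+1)B^n$. The elements of $1+p^{m+2}\mathcal O$ are $p^m$-th powers, so
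they act trivially. The mod $p$ cohomology of this uniform group is generated in
dimension one \cite{laz}, and its Frattini subgroup is
$\St_l=1+p^{m+3}\mathcal O$, where $l=n(m+3)$. So every
$z\in H^j(\St_1,E_*(N/J))$ restricts to zero on $\St_l$.

On $E_0(BP)/I_n=\F_{p^n}[t_1,t_2,\dots]$, the group $\St_i$ fixes
$t_1,\dots,t_{i-1}$, and $\St_i/\St_{i+1}$ translates $t_i$ by the elements of
$\F_{p^n}$. Since $\sum_{c\in\F_{p^n}}(t_i+c)^{p^n-1}=-1$, the element
$\prod_{i<l}(-t_i^{p^n-1})$ is fixed by $\St_l$, and its trace to $\St_1$ is $1$.
The $B$-th power map is an equivariant ring homomorphism
$E_0(BP)/I_n\to E_0(BP)/J$. It carries this element to an element
$u\in E_0(\Gamma_{D'}/J)$ with the same two properties, where $D'=4Bp^{n+l}$. Then
$z\ox1={\rm cor}({\rm res}(z)\ox u)=0$, and the claim follows from Theorem
\ref{morava}.

By the claim, the connecting map
$H^{j-1}(v_n^{-1}N'/J)\to H^j(v_n^{-1}N/J)$ is onto for
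$N'=N\ox(\Gamma_{D'}/BP_*)$. Starting from $BP_*$ and applying this $s$ times, we
find a comodule $N$, of width $D$ bounded by a fixed power of $B$, such that
$H^0(v_n^{-1}N/J)$ maps onto $H^s(v_n^{-1}BP_*/J)$. The connecting maps also exist
before inverting $v_n$. So it suffices to show that a primitive
$z\in v_n^{-1}N/J$ lies in $N/J$ if its degree $t$ exceeds a fixed multiple of
$D+B$.

Write $z$ as a sum of monomials in the $v_i$ times basis elements, and call the sum
of the exponents of a monomial its weight. Let $w$ be the least weight that occurs.
The part of $z$ of weight $w$ is a $G$-invariant element of
\[
q_n^{-1}Q/(q_0,q_1^{a_1},\dots,q_{n-1}^{a_{n-1}})\ox N/(p,v_1,v_2,\dots)N.
\]
This module has a finite filtration whose quotients are copies of
$q_n^{-1}Q/(q_0,\dots,q_{n-1})$, generated by the products of basis elements with
monomials in $q_1,\dots,q_{n-1}$. The invariants of each copy are
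$\F_p[q_n^{\pm1}]$, as the embedding $q_{n+i}/q_n\mapsto t_i^{p^n}$ shows. Hence
some monomial of weight $w$ in $z$ involves no $v_i$ with $i>n$, and so
$t\le w|v_n|+D$. On the other hand, a monomial of $z$ with a negative power of
$v_n$ has weight at most $nB+t/|v_{n+1}|$. If one occurs, then
$(t-D)/|v_n|\le nB+t/|v_{n+1}|$, which bounds $t$ as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanish}]
Let $J$ have size $B$. By the long exact sequences, $H^s(BP_*/J)$ is built from
subquotients of $2^{n-1}$ of the groups $H^i(BP_*/p)$ with $i<s+n$, each shifted
upward in degree. The groups $H^{s,t}(v_n^{-1}BP_*/J)$ have period $B|v_n|$ in $t$.
Average their dimensions over $T<t\le2T$, where $T=B^C|v_n|$ for a large integer
$C$. Lemmas \ref{rank} and \ref{birth} give
\begin{equation}\label{avg}
\int_\Omega\dim H^{s,\tau}(v_n^{-1}BP_*/J)\,d\tau=O((\log B)^{C'})
\end{equation}
for some $C'$, uniformly in $J$.

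Write $H^s(J)$ for $H^s(v_n^{-1}BP_*/J)$. Let $c$ and $A\ge p$ be powers of $p$,
and put $c_i=cA^{i-1}$. For $1\le h\le n$, consider the following ideals of size
$c_n$:
\begin{align*}
J_h&=(p,v_1^{c_2-c_1},\dots,v_{h-1}^{c_h-c_{h-1}},
      v_h^{c_{h+1}},\dots,v_{n-1}^{c_n}),\\
J'_h&=(p,v_1^{c_2-c_1},\dots,v_{h-1}^{c_h-c_{h-1}},
      v_h^{c_h},\dots,v_{n-1}^{c_{n-1}}).
\end{align*}
Let $\ell$ be the largest of the integrals \eqref{avg} for $J=J_h$ and $s<n$. We
claim that for $s<n-h$, the reduction $\rho_h\colon H^s(J_h)\to H^s(J_h')$ is zero
outside a set of degrees of measure at most $(n-h)\ell/A$.

This is trivial for $h=n$, and we use downward induction. The element
$y=v_h^{c_h}$ acts on $H^s(J_h)$ with $y^A=0$. Counting Jordan blocks over one
period, we see that the average rank of $y^{A-1}$ is at most $\ell/A$. So
$y^{A-1}$ is zero outside a set of degrees of that measure. Suppose that
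$y^{A-1}z=0$, and consider the exact sequence
\[
0\to BP_*/(J_h,y)\xrightarrow{y^{A-1}}BP_*/J_h\to BP_*/J_{h+1}\to0.
\]
The reduction of $z$ modulo $y$ is $\delta(z')$ for some $z'\in H^{s-1}(J_{h+1})$.
Lower the exponent of $v_i$ to $c_i$ for all $i>h$ in this sequence. Naturality then
gives $\rho_h(z)=\delta\rho_{h+1}(z')$, which proves the claim.

Take $h=1$ and let $A$ tend to infinity. Then $\ell/A$ tends to zero by
\eqref{avg}. So for $s<n-1$ and almost every $\tau$, the group
$\wH^{s,\tau}(BP_*/p)$ maps to zero in $H^s(p,v_1^c,\dots,v_{n-1}^c)$. As $c$ is
arbitrary, the group itself vanishes for almost every $\tau$. Discard the integer
translates of the exceptional set, and also those $\tau$ whose image in $\Z_p$ is
an integer. The long exact sequences now give the theorem for $h\ge1$.

Finally, the central element $1+p$ of $\G$ acts on $E_\tau(BP_*)$ by the scalar
$(1+p)^{\pm\tau/2}\ne1$ for even $\tau$, and the module is zero for odd $\tau$. So
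a power of $p$ kills $\wH^{s,\tau}BP_*$. Multiplication by $p$ is injective on this
group for $s<n$ by the case $h=1$, and the case $h=0$ follows.
\end{proof}

\section{Greek letter elements}

Let $\delta_h$ be the connecting homomorphism of
\[
0\to BP_*/I_h\xrightarrow{v_h}BP_*/I_h\to BP_*/I_{h+1}\to0,
\]
where $v_0=p$. The Greek letter elements of \cite{mrw} are
\[
\aln_t=\delta_0\delta_1\cdots\delta_{n-1}(v_n^t)\in H^{n,d(t)}BP_*,\qquad
d(t)=t|v_n|-\sum_{i<n}|v_i|.
\]
For $t\in\Z_p$, the same formulas define $d(t)\in\Omega$ and
$\aln_t\in\wH^{n,d(t)}BP_*$. The map $d$ is an isomorphism onto a coset of an open
subgroup, so $d(t)$ is generic for almost every $t\in\Z_p$.

We use parts (1) and (2) of Theorem \ref{greek} here. They are proved in the next
section, independently of this one. Part (3) is the case $Z=S$ of the following
proposition.

\begin{proposition}\label{detect}
Let $i\colon S\to Z$ be a map of finite spectra such that $BP_*(Z)$ is free and
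$i_*(1)$ is part of a basis. Then $i_*(x_t)\ne0$ for almost all of the $t$ in
Theorem \ref{greek}. If $p\nmid n$, then for almost all of these $t$ we have
$i_*(x_t-pz)\ne0$ for every $z\in\pi_*(S)$ of the same dimension.
\end{proposition}

\begin{proof}
Take a tower $M_1\leftarrow M_2\leftarrow\cdots$ of generalized Moore spectra of
type $n$ under $S$, with $BP_*(M_j)=BP_*/J_j$ for a cofinal sequence of ideals $J_j$
\cite[\S4]{hst}. For $W=S$ or $Z$, the Adams-Novikov $E_2$-term of $L_n(W\sm M_j)$
is the finite group
\[
R_j^{s,d}(W)=H^{s,d}(v_n^{-1}BP_*(W)/J_j).
\]

First let $t\in\Z_p$ be such that $d=d(t)$ is generic. The comodule $BP_*(Z)/BP_*$
is a finite extension of suspensions of $BP_*$. By Theorem \ref{vanish}, we have
$\wH^{s,d+l}BP_*(W)=0$ for $s<n$ and $l\in\Z$. By the same theorem, all maps in
\[
\wH^0(BP_*/I_n)\to\wH^1(BP_*/I_{n-1})\to\dots\to\wH^nBP_*\to\wH^nBP_*(Z)
\]
are injective in generic degrees. So $i_*(\aln_t)\ne0$. As the groups $R_j^{s,d}$
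are finite, we may choose $j_0<j_1<\dots<j_{2n}$ such that
\begin{enumerate}
\item[(a)] the image of $\aln_t$ in $R_{j_0}^{n,d}(Z)$ is nonzero, and
\item[(b)] each map $R_{j_{m+1}}^{s,d+l}(W)\to R_{j_m}^{s,d+l}(W)$ is zero for
$s<n$, $|l|\le n$ and $W=S,Z$.
\end{enumerate}
For fixed indices, these conditions are locally constant in $t$. Hence the set of
$t$ for which such indices exist is open in $\Z_p$, and has measure one. It
contains finite unions of residue classes of measure arbitrarily close to one, and
so it contains almost all integers.

Now let $t$ be an integer in this set for which $x_t$ is defined. Let $z=0$ if
$p\mid n$, and let $z\in\pi_{d-n}(S)$ be arbitrary otherwise. By (b), each step down
the tower raises the filtration of the image of $z$, until it reaches $n$. So the
image of $z$ in $L_nM_{j_n}$ is represented by some
$\overline z\in R^{n,d}_{j_n}(S)$. Since $t\equiv-1\bmod p$, we have
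$d/2\equiv n\bmod p$. If $p\nmid n$, then $(1+p)^{d/2}-1$ is a unit multiple of
$p$. It kills $R^{n,d}_{j_n}(S)$, because $1+p$ is central in $\G$. So
$p\overline z=0$ in either case, and the image of $x_t-pz$ in
$L_n(Z\sm M_{j_n})$ is represented by $\aln_t$.

Suppose that $i_*(x_t-pz)=0$. Let $B_r(j)\subset R_j^{n,d}(Z)$ be the subgroup of
elements that are boundaries under $d_2,\dots,d_r$, with $B_1(j)=0$. Then
$\aln_t\in B_n(j_n)$. The source of $d_r$ is a subquotient of
$R_j^{n-r,d-r+1}(Z)$, so (b) shows that $B_r(j_{m+1})$ maps into $B_{r-1}(j_m)$.
Hence $\aln_t$ is zero in $R^{n,d}_{j_0}(Z)$, contrary to (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The homotopy of a wedge of spheres is free. Conversely, let $X$ be a nontrivial
finite $p$-local spectrum with $\pi_*(X)$ finitely generated. Give $X$ a minimal
cell structure, and suspend it so that its top cells have dimension zero. The
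projection $f\colon X\to S$ to a top cell is nonzero in mod $p$ homology. Choose
$n$ prime to $p$ such that $X$ has no cells below dimension $-n$. By Theorem
\ref{greek}(2), the finitely generated ideal $f_*\pi_*(X)$ contains every $x_t$.

If this ideal is proper, then it lies in $(p,y_1,\dots,y_r)$ for some elements
$y_j$ of positive dimension. Let $Z$ be obtained from $S$ by attaching a cell along
each $y_j$. For each $t$ there is then an element $z$ such that $x_t-pz$ vanishes in
$\pi_*(Z)$. This contradicts Proposition \ref{detect}. So the ideal contains $1$,
and $X\simeq S\vee X'$. The module $\pi_*(X')$ is again finitely generated, and we
conclude by induction on the dimension of $H_*(X;\F_p)$.

If $X$ is integral, we apply this at every prime. We find that $H_*(X;\Z)$ is free
and that the Hurewicz map is onto. So $X$ is a wedge of spheres.
\end{proof}

\begin{proof}[Proof of Corollary \ref{incoh}]
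Let $I$ be a proper homogeneous ideal which is finitely presented. Its generators
define a map $g\colon F\to S$ from a finite wedge of spheres, and $g$ is zero in
mod $p$ homology. Let $X$ be the fiber of $g$. Then $\pi_*(X)$ is an extension of
$\ker g_*$ by a cyclic module, and so it is finitely generated. By Theorem
\ref{main}, $X$ is a wedge of spheres. Since $X\to F$ is onto in mod $p$ homology,
it restricts to an equivalence on a subwedge. Hence $g$ is null and $I=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gh}]
After suspending, we may assume that $f_*(x)\ne0$ for some $x\in H_0(X;\F_p)$.
Since $Y$ has torsion-free homology, $BP^0(Y)\to H^0(Y;\F_p)$ is onto. So there is
a map $u\colon Y\to Z$ to a finite skeleton of $BP$ with $u_*f_*(x)=1$. Let $X'$ be
the fiber of $X\to Z\to Z/S$. As $H_0(Z/S;\F_p)=0$, the class $x$ lifts to $X'$, and
the induced map $X'\to S$ is nonzero in mod $p$ homology. For large $n$, Theorem
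\ref{greek}(2) lifts each $x_t$ to $X'$. The image $\xi_t\in\pi_*(X)$ of a lift
satisfies $u_*f_*(\xi_t)=i_*(x_t)$. This is nonzero for almost all $t$ by
Proposition \ref{detect}.
\end{proof}

\section{$\aln_t$ in the homotopy of spheres}

Put $K=K(\Z/p,n)$ and $e=(p^n-1)/(p-1)$. Let $T(n)$ be the telescope of a
$v_n$-self map of a finite spectrum of type $n$. We need the following results.

\begin{theorem}[Ravenel-Wilson \cite{rw}; for $p=2$, the appendix of \cite{jw}]
\label{rw}
The reduced $K(m)$-homology of $K$ is zero for $m<n$, and
$K(n)_*(K)=K(n)_*[a]/(a^p\pm v_na)$ for a primitive element $a$ of degree $2e$. The
annihilator of the fundamental class $\iota\in BP_n(K)$ is $I_n$.
\end{theorem}

\begin{theorem}[Carmeli-Schlank-Yanovski \cite{csy}]\label{amb}
For every $m\ge1$, the spectrum $L_{T(m)}\Sigma^\infty K$ is dualizable in the
$T(m)$-local category.
\end{theorem}

Until the end of Lemma \ref{twist}, we work in the $T(n)$-local category, and write
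$X^j$ for a smash power. An object is \emph{compact} if it is a retract of the
localization of a finite spectrum of type $n$. The smash product of a compact and a
dualizable object is compact. A compact object is $K(m)$-acyclic for all $m\ne n$,
including $m=\infty$. So the nilpotence theorem \cite[Theorem 3]{hs} gives:

\begin{enumerate}
\item[(N)] If $\phi$ is a map of dualizable objects with $K(n)_*(\phi)=0$ and $F$
is compact, then $\phi^{\sm j}\sm F=0$ for large $j$. In particular, a dualizable
$K(n)$-acyclic object is zero, and a self map of a compact object which is zero on
$K(n)_*$ is nilpotent. The last statement also holds for self maps twisted by an
invertible object.
\end{enumerate}

The group $\F_p^\times$ acts on $K$. Let $L$ be the summand of $\Sigma^\infty K$ on
which it acts by the Teichm\"uller character. This summand contains the bottom
cell, and $K(n)_*(L)$ is spanned by $a$. By Theorem \ref{amb} and (N), $L$ is
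invertible. The multiplication $L^p\to L$ is a $K(n)$-isomorphism, and so
$L^{p-1}\simeq S$. This is the invertible object studied in \cite{csy2}, and a
$K(n)$-local analogue appears in \cite{west}. We must compare it with an ordinary
sphere.

\begin{lemma}\label{twist}
If $F$ is a finite spectrum of type $n$, then for all large $k$ there is a
$T(n)$-local equivalence $L\sm F\simeq\Sigma^{2ep^k}F$.
\end{lemma}

\begin{proof}
By \cite[Theorem 9]{hs}, $F$ has a self map inducing $v_n^{p^k}$ on $K(n)_*$ for
all large $k$. For $p=2$ this proves the lemma, since $L\simeq S$ and $2e=|v_n|$.
So let $p$ be odd, and put $U=\Sigma^{2e}L^{-1}$. The class $a$ identifies
$K(n)_*(U)$ with $K(n)_*$. The symmetry $\epsilon$ of $U\sm U$ is the identity,
because the idempotent $(1-\epsilon)/2$ is zero on $K(n)_*$.

For a compact object $X$, call a map $U^{p^k}\sm X\to X$ \emph{good} if it induces
the identity of $K(n)_*(X)$. A good map is an equivalence, and its $p$-fold iterate
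is good. As $L^{p^k}\simeq L$, it suffices to show that $F$ has a good map.

\smallskip\noindent\emph{Step 1: it suffices to find one nonzero compact object
with a good map.}
We follow \cite[\S3]{hs}. The compact objects with a good map are closed under
wedges, retracts and smash products with dualizable objects. Let $f$ be a good map
of $X$. Left and right composition with $f$ are commuting twisted self maps of
$DX\sm X$. Their difference is nilpotent by (N), and is killed by a power of $p$.
So their $p^j$-th iterates agree for large $j$, and $f^{p^j}$ commutes with every
self map of $X$. Taking $X=X_1\vee X_2$, we see that suitable good maps commute
with a given map $X_1\to X_2$. The induced map of the cofiber is unipotent on
$K(n)_*$, so its $p$-th iterate is good. Thus the objects with a good map form a
thick ideal.

Suppose that this ideal contains $X\ne0$. The map $\phi\colon I\to S$ from the fiber
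of $S\to DX\sm X$ is zero on $K(n)_*$. By (N), $F$ is a retract of the cofiber of
$\phi^{\sm j}\sm F$ for some $j$, and this cofiber lies in the ideal.

\smallskip\noindent\emph{Step 2: a twisted self map with a distinguished
eigenvalue.}
The Hopf algebra $K(n)_*K(n)$ is unipotent, because $\St_1$ is a pro-$p$ group. So
the generator $a$ of the rank one comodule $K(n)_*(L)$ is primitive. That is, the
element $a\in\pi_{2e}(L\sm K(n))$ has $K(n)$-Hurewicz image $a\ox1$. Write $K(n)$
as a filtered colimit of finite spectra under $S$, before localizing. At some
finite stage $W$, we obtain maps
\[
i\colon S\to W\quad\text{and}\quad w\colon U\to W\quad\text{with}\quad
K(n)_*(w)=K(n)_*(i)\ne0.
\]
This is preserved if we replace $U$, $W$, $i$ and $w$ by their $p^k$-th smash
powers. Since the original $U$ satisfies $U^{p-1}\simeq S^{|v_n|}$, we may thus
assume that there is an equivalence $U^{p-1}\sm F\to F$ which induces the identity
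on $K(n)_*$.

This equivalence defines a cyclic shift $x\colon U\sm C_0\to C_0$ of
$C_0=\bigvee_{j=0}^{p-2}U^j\sm F$. On $K(n)_*(C_0)$ we have $x^{p-1}=1$, and the
eigenspace of each $\zeta\in\F_p^\times$ is a copy of $V=K(n)_*(F)$. Let $C$ be the
cofiber of
\[
\sigma=w\sm1-i\sm x\colon U\sm C_0\to W\sm C_0.
\]
As $\epsilon=1$, the map $\sigma$ commutes with $x$. So $x$ extends to an
equivalence $x\colon U\sm C\to C$. On $K(n)_*$, the map $\sigma$ is
$i_*\ox(1-x)$. Put $\overline W=K(n)_*(W)/i_*K(n)_*$. The generalized eigenspaces of
$x$ on $K(n)_*(C)$ are then, as graded vector spaces,
\[
V_\zeta\cong\overline W\ox V\quad(\zeta\ne1),\qquad
V_1\cong(\overline W\ox V)\oplus V\oplus\Sigma V.
\]
Replacing $x$ and $U$ by $p^j$-th powers, we may assume that $x$ acts on each
$V_\zeta$ by the scalar $\zeta$.

\smallskip\noindent\emph{Step 3: removing the other eigenvalues.}
We use the idempotents of J. Smith \cite[Appendix C]{orange}. For $l\ge1$, consider
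the partition $((p-1)l,(p-1)(l-1),\dots,p-1)$, and let $r$ be its size. No hook
length of this partition is divisible by $p$. So its Young symmetrizer gives an
idempotent $\theta\in\Z_{(p)}[\Sigma_r]$. Let $V'$ be a graded vector space whose
even and odd parts have dimensions $d_0$ and $d_1$. By the hook theorem \cite{br},
\[
\theta V'^{\ox r}\ne0\quad\text{if and only if}\quad l\le d_0+d_1/(p-1).
\]
This holds in characteristic $p$ too, since $\theta$ is an idempotent over
$\Z_{(p)}$. Both dimensions of $V_1$ exceed those of the other $V_\zeta$. So we may
choose $l$ such that $\theta V_1^{\ox r}\ne0$ and $\theta V_\zeta^{\ox r}=0$ for
$\zeta\ne1$.

Let $x_j\colon U\sm C^r\to C^r$ act by $x$ on the $j$-th factor. The self map
\[
y=\theta\circ\prod_{j=2}^r\Bigl(-\sum_{m=0}^{p-2}(x_1x_j^{-1})^m\Bigr)
\]
of $C^r$ induces the projection onto $\theta V_1^{\ox r}$, because the product
induces the projection onto $\bigoplus_\zeta V_\zeta^{\ox r}$. By (N), $y^2-y$ is
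nilpotent. So some polynomial in $y$ is an idempotent with the same effect on
$K(n)_*$. It splits off a compact object $X$ with
$K(n)_*(X)=\theta V_1^{\ox r}\ne0$. The composite
$U\sm X\to U\sm C^r\xrightarrow{x_1}C^r\to X$ is good, and Step 1 finishes the
proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{greek}(1) and (2)]
We return to $p$-local spectra. By Theorems \ref{rw} and \ref{amb} and by (N) at
the lower heights, $L$ is $T(m)$-acyclic for $0<m<n$. It is also rationally
acyclic, so $L_{n-1}^fL=0$. The fiber of $S\to L_{n-1}^fS$ is the colimit of the
duals $DM_j$ of a tower of generalized Moore spectra of type $n$ \cite{ms}. Hence
\[
L\simeq{\rm hocolim}_j\,L\sm DM_j.
\]
Each $DM_j$ is a desuspension of a generalized Moore spectrum, and $DM_j\to S$ is
the projection to its top cell.

Let $K'$ be the suspension spectrum of a finite $2n$-skeleton of $K$. The map
$K'\to L$ lifts to $L\sm F$, where $F=DM_j$ for some $j$. Let
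$\tilde\iota\in BP_n(L\sm F)$ be the image of $\iota$. By Theorem \ref{rw},
$\tilde\iota$ remains nonzero after inverting $v_n$. After increasing $j$, we also
have $I_n\tilde\iota=0$.

Choose $k\ge1$ such that Lemma \ref{twist} holds and $F$ has a $v_n$-self map $v$
of degree $p^k|v_n|$. We obtain a map
\[
K'\to L\sm F\to L_{T(n)}(L\sm F)\simeq\Sigma^{2ep^k}v^{-1}F.
\]
As $K'$ is finite, this factors through the $s$-th stage of the telescope for all
large $s$. Put $t=p^ks-(p^k-1)/(p-1)$. These $t$ are all the large solutions of
$(p-1)t\equiv1\bmod p^k$, and $sp^k|v_n|-2ep^k=d(t)-2n$. So we have maps
\[
g_t\colon\Sigma^{d(t)-2n}K'\to F\to S.
\]

Up to suspension, $BP_*(F)=BP_*/J$ with
$J=(p^{a_0},v_1^{a_1},\dots,v_{n-1}^{a_{n-1}})$, and this injects into
$BP_*(v^{-1}F)=v_n^{-1}BP_*/J$. So the Hurewicz image in $BP_*/J$ of the bottom cell
of $K'$ is a nonzero primitive killed by $I_n$. The subcomodule killed by $I_n$ is
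a copy of $BP_*/I_n$, whose primitives are $\F_p[v_n]$. By degree, the Hurewicz
image is a unit multiple of
\[
p^{a_0-1}v_1^{a_1-1}\cdots v_{n-1}^{a_{n-1}-1}v_n^t.
\]
The $n$ connecting homomorphisms for $J$ carry this element to $\aln_t$, by
naturality. Let $x_t$ be the restriction of $g_t$ to the bottom cell. By the
Geometric Boundary Theorem \cite[2.3.4]{green}, $\aln_t$ is a permanent cycle, and
it represents $x_t$ once $g_t$ is multiplied by a suitable unit. As
$\pi_n(K')=\Z/p$, we have $px_t=0$. This proves (1).

Now let $f\colon X\to S$ be as in (2). The fiber of $K'\to\Sigma^nH\F_p$ is
$(2n-1)$-connected by the Freudenthal theorem. Its smash product with $X$ is
therefore $(n-1)$-connected, and $\pi_n(K'\sm X)\to H_0(X;\F_p)$ is onto. Since
$\pi_n(K')=H_0(S;\F_p)$, there is an element $\xi\in\pi_n(K'\sm X)$ which
$1\sm f$ carries to the bottom cell of $K'$. Then $(g_t\sm1)_*(\xi)\in\pi_*(X)$ is
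mapped by $f$ to $x_t$.
\end{proof}

\section{Remarks}

\subsection{On the congruence}
The integers $t$ of Theorem \ref{greek} approximate the $p$-adic number $1/(p-1)$.
For $n=1$ and $p=2$, this agrees with the survival of $\al_{4s+1}$. For $n=2$ and
$p=3$, it agrees with the survival of $\beta_{9s+5}$ \cite{bp}. Our proof gives no
bound on $k$, because it uses the nilpotence theorem.

\subsection{On products with $x_t$}
Let $y\in\pi_j(S)$ with $0<j<n$. Theorem \ref{greek}(2), applied to the projection
of the mapping cone of $y$ to its top cell, shows that $yx_t=0$. Our congruence
implies $p\mid t+1$. It is worth noting that in this residue class, the image of
$\gamma_t$ in $H^*S(3)$ computed in \cite{ks} is nonzero, while that of
$\al_1\gamma_t$ is zero.

\subsection{On the generating hypothesis}
The full hypothesis is not proved here, even for the target $S$. Theorem
\ref{greek}(2) says nothing about maps which are zero in mod $p$ homology. For a
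target with torsion, the vanishing used in Proposition \ref{detect} can fail below
dimension $n$.

\end{document}
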